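# Polynomial resolvent estimates for almost every metric, with arbitrary trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider manifolds with Euclidean ends, of any dimension $n\ge2$, with no assumption on the trapped set. We prove that for almost every $C^k$ metric in each conformal class, $k$ large, the cutoff resolvent is polynomially bounded at all high frequencies. For almost every smooth metric it is bounded by any prescribed function which grows faster than all powers, and this is sharp. Thus exponential resolvent growth and logarithmic wave decay almost never occur, even when the trapping is stable. The proof also gives polynomial lower bounds for the mass of all eigenfunctions in a given open subset of a closed manifold.

## 1. Introduction

This paper concerns the effect of trapping on the resolvent $R(\lambda)=(-\Delta_g-\lambda^2)^{-1}$. When no geodesic is trapped, one has for $\chi\in C_c^\infty$
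$$\|\chi R(\lambda\pm i0)\chi\|_{L^2\to L^2}\le C\lambda^{-1},\qquad \lambda\ge1,$$
which is the stationary form of local smoothing for the Schrödinger equation. Trapping forces a loss [Do]. The loss is logarithmic for thin hyperbolic trapped sets [NZ]. Christianson and Wunsch [CW], and Christianson and Metcalfe [CM], found surfaces of revolution on which it is a power of $\lambda$. For a class of warped products, Christianson [Ch] showed that the norm is either $O(\lambda^\epsilon)$ or not polynomially bounded. For arbitrary trapping there is Burq's bound $e^{C\lambda}$ [Bu, CV], which is attained in symmetric examples with stable trapping [Ra1].

Two results show that large values are rare. Lafontaine, Spence and Wunsch [LSW] proved a polynomial bound outside a small set of frequencies. Spence, Wunsch and Zou [SWZ] proved one at each frequency, outside a small set of perturbations of the wave speed which depends on that frequency. In both cases a given medium keeps its exceptional frequencies, and these govern the uniform decay of waves. Our main result is that a typical metric satisfies a polynomial bound with no exceptional frequencies.

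We first describe the setting. Let $X$ be a connected manifold without boundary, of dimension $n\geq 2$, made of a compact set $X_0$ and finitely many ends $\{x\in\mathbb R^n:|x|>R_0\}$. The background metric $g$ is Euclidean on the ends. Fix $\zeta\in C_c^\infty(X)$ with $\zeta\ge0$, and assume that
$$\text{every complete bounded geodesic of } g \text{ meets } \{\zeta>0\}.\tag{1.1}$$
If $\zeta>0$ on $X_0$, then (1.1) holds for every $g$.

Write $X_r=X_0\cup\{|x|\le r\}$ and take $R_1>2R_0$ with $\operatorname{supp}\zeta\subset X_{R_1/2}$. Let $M$ be the double of $X_{6R_1}$. Fix a smooth metric $\hat g$ on $M$ and a real orthonormal basis $e_1,e_2,\dots$ of its eigenfunctions, ordered by eigenvalue. Given independent standard Gaussians $\xi_j$ and numbers $a_j>0$, set
$$\phi=\zeta\sum_j a_j\xi_je_j,\qquad g_\phi=e^{2\phi}g.\tag{1.2}$$
Throughout, $k_0$ is a large integer depending only on $n$, the metric $g$ is of class $C^{k_0}$, and $\sum a_j\|e_j\|_{C^{k_0}}<\infty$. We call $F:[1,\infty)\to[1,\infty)$ *superpolynomial* if $\lambda^{-N}F(\lambda)\to\infty$ for every $N$.

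**Theorem 1 (Resolvent estimate).** *Assume (1.1), and let $R_\phi$ be the resolvent of $g_\phi$.*

*(i) Suppose $a_j\ge cj^{-s}$ for some $c,s>0$. Then almost surely there is $N$ such that, for every $\chi\in C_c^\infty(X)$,*
$$\|\chi R_\phi(\lambda\pm i0)\chi\|_{L^2\to L^2}\le C_{\chi,\phi}\,\lambda^N\qquad\text{for all }\lambda\ge1.$$

*(ii) Let $F$ be superpolynomial. There is a rapidly decreasing sequence $a_j$, independent of $g$, such that almost surely $\phi\in C^\infty$ and, for every $\chi\in C_c^\infty(X)$,*
$$\|\chi R_\phi(\lambda\pm i0)\chi\|_{L^2\to L^2}\le C_{\chi,\phi}\,F(\lambda)\qquad\text{for all }\lambda\ge1.$$
*The same holds for the sequence $\epsilon a_j$, for any $\epsilon>0$.*

*Part (ii) is sharp: for smooth metrics, no choice of rapidly decreasing $a_j$ gives the conclusion of (i) in general.*

**Remark 1.1.** Given $k\ge k_0$, the choice $a_j=\epsilon j^{-s}$ with $s$ large makes $\phi$ of class $C^k$. The law of $\phi$ does not depend on $g$. So the bounds are prevalent, in the sense of [HSY], among $C^k$ and $C^\infty$ conformal factors respectively. In particular they hold on dense sets.

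**Remark 1.2.** The perturbation need not remove stable trapping. Elliptic closed geodesics with simple Floquet multipliers persist, for example. What happens is that the perturbation scatters a trapped wave into directions which escape. This mechanism is familiar in the physics of optical resonators [GPI].

**Remark 1.3.** Our exponent $N$ is large, and depends on $s$ and on the size of the metric. We do not determine its optimal value, and we do not treat boundaries.

Theorem 1 comes from an estimate on closed manifolds. For all metrics the corresponding constant is $e^{C\lambda}$ (see [DF] for eigenfunctions), which is attained on the sphere.

**Theorem 2.** *Let $M$ be any closed connected manifold of dimension $n\ge2$, let $U\subset M$ be open and nonempty, and let $0\le\zeta\in C^\infty(M)$. Suppose every geodesic of $g$ meets $U\cup\{\zeta>0\}$, and define $g_\phi$ by (1.2). Almost surely, for all large $\lambda$ and all $u\in H^2(M)$,*
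$$\|u\|_{L^2(M)}\le F(\lambda)\big(\|(\Delta_{g_\phi}+\lambda^2)u\|_{L^2(M)}+\|u\|_{L^2(U)}\big).\tag{1.3}$$
*Here either $a_j\ge cj^{-s}$ and $F=\lambda^{N}$ with $N$ depending on $\phi$, or $F$ is a given superpolynomial function and $a_j$ is any positive multiple of a rapidly decreasing sequence independent of $g$.*

Theorem 1 also improves the general decay rate, which is a power of $1/\log t$ [Bu].

**Corollary 1.4.** *Let $H=-\Delta_{g_\phi}$ on $X$, and let $\psi\in C^\infty(\mathbb R)$ be $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. In case (i), almost surely there are $N',\gamma>0$ such that, for $\chi\in C_c^\infty(X)$,*
$$\int_{\mathbb R}\|\chi e^{-itH}\psi(\sqrt H)u_0\|_{L^2}^2\,dt\le C\|(1+H)^{N'}u_0\|^2_{L^2},$$
$$\|\chi e^{it\sqrt H}\psi(\sqrt H)(1+H)^{-1}\chi\|_{L^2\to L^2}\le Ct^{-\gamma},\qquad t\ge1.$$
*Given an increasing function $1\le G(t)=t^{o(1)}$, one can choose $a_j$ rapidly decreasing so that the last norm is almost surely $O(1/G(t))$.*

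## 2. Resolvent estimates

We work in the setting of Theorem 2 and write $H=H_g=-\Delta_g$. Distances and balls refer to $\hat g$ unless marked otherwise. For $B\geq 1$, let $\mathcal G_B$ be the set of metrics with $g\ge\hat g/B$ and $\|g\|_{C^{k_0}}\le B$ for which every geodesic segment of length $B$ meets
$$\{\zeta>1/B\}\cup\{x:\operatorname{dist}(x,M\setminus U)>1/B\}.$$
The main step is the following.

**Proposition 2.1.** *For all integers $B\geq1$ and $s\ge20$ there are $N,\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$ be a power of $2$, and suppose $a_j\ge B^{-1}j^{-s}$ for $j\le\lambda^N$. Then for every $g$, outside an event of probability at most $1/\lambda$, either $g_\phi\notin\mathcal G_B$ or*
$$\|u\|\le\lambda^N\big(\|(H_{g_\phi}-\mu^2)u\|+\|u\|_{L^2(U)}\big)\qquad\text{for all } u\in H^2,\ \mu\in[\lambda,2\lambda].\tag{2.1}$$

### 2.1. Reduction to Proposition 2.1

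*Proof of Theorem 2.* Since $\zeta\ge0$, both $\phi$ and $d\phi$ vanish where $\zeta$ does. So a $g_\phi$-geodesic which avoids $\{\zeta>0\}$ is a $g$-geodesic, and it meets $U$. By compactness, $g_\phi\in\mathcal G_B$ for all large $B$. The Borel–Cantelli lemma now gives the polynomial case.

Let $F$ be superpolynomial, and let $N_m,\lambda_m$ be the constants for $B=s=m\geq 20$. Enlarge the $\lambda_m$ so that they increase to infinity and $F(\lambda)\ge\lambda^{N_m}$ for $\lambda\ge\lambda_m$. Choose increasing integers $J_m\ge\lambda_{m+1}^{N_m}$, with $J_{19}=0$, and put $a_j=j^{-m}$ for $J_{m-1}<j\le J_m$. This sequence decreases rapidly. If $m\ge1/\epsilon$ and $\lambda_m\le\lambda<\lambda_{m+1}$, the proposition applies to $\epsilon a_j$ with $B=s=m$. Borel–Cantelli again concludes. ∎

*Proof of the estimates in Theorem 1.* Extend $g$ from $X_{5R_1}$ to $M$ and take $U=M\setminus X_{3R_1}$. By (1.1), Theorem 2 applies. It gives (1.3) with $F_1=\lambda^N$ in case (i), and with $F_1=\min(F^{1/3},e^{\sqrt\lambda})$ in case (ii). The cutoff resolvent is continuous for $\lambda>0$, by Rellich's theorem and unique continuation [DZ, Ch. 4]. So we may take $\lambda$ large.

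Let $u=R_\phi(\lambda+i0)f$ with $f$ compactly supported. After subtracting cut-off free outgoing solutions on the ends, we may assume $\operatorname{supp}f\subset X_{3R_1/4}$. We recall an exterior estimate of the type used in [Bu]. For $r=|x|\ge R_1$, expand in spherical harmonics on all the ends:
$$u=\sum c_l\,r^{1-n/2}H^{(1)}_{\nu_l}(\lambda r)Y_l,\qquad \int_{|x|=r}|u|^2=\sum|c_l|^2y_l(r),\qquad y_l=r|H^{(1)}_{\nu_l}(\lambda r)|^2 .$$
Green's formula gives $\frac2\pi\sum|c_l|^2=|\operatorname{Im}\langle u,f\rangle|$.

If $\nu_l\le2\lambda R_1$, then $y_l(r)\le C/\lambda$ for $r\ge5R_1/2$. If $\nu_l>2\lambda R_1$, then $y_l$ is decreasing. Both facts are in [Wa, §13.74]. In the second case Bessel's equation gives $y_l''\ge\lambda^2y_l$ on $[R_1,3R_1/2]$, so $y_l(r)\le Ce^{-c\lambda}y_l(R_1)$ for $r\ge3R_1/2$. Hence, for bounded $\Omega\subset\{|x|\ge5R_1/2\}$,
$$\|u\|_{L^2(\Omega)}^2\le C\|f\|\,\|u\|_{L^2(X_{3R_1})}+Ce^{-c\lambda}\|u\|^2_{L^2(X_{3R_1})}.\tag{2.2}$$

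Apply (1.3) to $\chi_1u$, where $\chi_1=1$ on $X_{3R_1}$ and $\operatorname{supp}\chi_1\subset X_{4R_1}$. With elliptic regularity this gives
$$\|u\|_{L^2(X_{3R_1})}\le CF_1\big(\|f\|+\lambda\|u\|_{L^2(5R_1/2<|x|<5R_1)}\big).$$
By (2.2), the norm of $u$ on any compact set is at most $C\lambda^2F_1^2\|f\|$. The other sign follows by conjugation. ∎

*Proof of Corollary 1.4.* The first estimate is Kato's smoothing theorem [Ka], applied on dyadic spectral intervals.

For the second, suppose the cutoff resolvents are $O(F)$ with $F$ increasing. Let $u=R_\phi(\lambda+i0)\chi f$, and let $W$ be a smooth vector field which vanishes near $X_{R_1}\cup\operatorname{supp}\chi$ and equals $x\cdot\nabla$ near infinity. By scaling, $\lambda\partial_\lambda u-Wu$ is outgoing. Its image under $H-\lambda^2$ is $2\lambda^2u-[H,W]u$, which has compact support and norm $O(\lambda^2F)\|f\|$. Thus $\|\partial_\lambda\chi R_\phi\chi\|\le C\lambda F^2$.

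Cut Stone's formula smoothly at frequency $\mu$ and integrate by parts once. This bounds the norm in the corollary by
$$C\big(\mu F(2\mu)^2/t+\mu^{-2}\big).$$
In case (i), take $\mu$ to be a small power of $t$. In the smooth case we may assume $G\to\infty$. Take $F(\lambda)^3=\inf\{t\ge1:2G(t)\ge\lambda\}$, which is superpolynomial, and $\mu=G(t)$. ∎

### 2.2. Standard estimates

From now on $B$ and $s$ are fixed. Constants may depend on them and on $M,\hat g,\zeta,U$, and $\lambda$ is large in terms of these. The notation $\lambda^{O(1)}$ is reserved for powers whose exponent depends **only on $n$**. The $L^2$ norms of metrics in $\mathcal G_B$ are uniformly equivalent. Put $Y=\{\zeta>1/(2B)\}$.

We use four standard facts for $g\in\mathcal G_B$.

**(a)** [Hö] The spectral projector of $\sqrt H$ on $[\mu,\mu+1]$ has diagonal at most $C(1+\mu)^{n-1}$. In particular, if $u$ has $H$-spectrum in $[\mu^2-1,\mu^2+1]$ with $\mu\in[\lambda,2\lambda]$, then
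$$\|u\|_\infty+\lambda^{-2}\|\nabla u\|_\infty\le C\lambda^{(n-1)/2}\|u\|.\tag{2.3}$$

**(b)** (Geometric control, [BLR].) For large $\mu$,
$$\|u\|\le C\big(\|(H-\mu^2)u\|+\|u\|_{L^2(Y\cup U)}\big).\tag{2.4}$$

**(c)** (Short-time parametrix, [Hö], [So, Ch. 4–5].) Let $\rho\in C_c^\infty(\mathbb R)$ be supported close enough to $0$, and write $d=d_g(x,x')$. The kernel of $\hat\rho(\sqrt H-\mu)=\int\rho(t)e^{-it(\sqrt H-\mu)}dt$ is
$$O\big(\mu^{n-1}(1+\mu d)^{-(n-1)/2}\big).\tag{2.5}$$
If $\rho=1$ near $0$ and $d\le\mu^{-3/4}$, it equals
$$(2\pi)^{1-n}\mu^{n-1}\Big(\int_{S^{n-1}}e^{i\mu d\,\omega_1}\,d\omega+O(\mu^{-1/2})\Big).\tag{2.6}$$

**(d)** (Propagation, [Zw].) Fix $K=K(n)$, $\kappa>0$ and a bounded time interval. Let $\gamma$ be a unit speed geodesic, and let $\sigma$ be a symbol, from a bounded family, supported in a sufficiently small fixed neighborhood of the initial covector of $\gamma$. Then
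$$e^{-it\sqrt H}\sigma(x,D/\mu)\quad\text{and}\quad(\sqrt H+\mu)^{-1}e^{-it\sqrt H}\sigma(x,D/\mu)$$
are $O(\mu^{-K})$ from $L^2(M)$ to $L^2(M\setminus B_g(\gamma(t),\kappa))$.

Each of these requires a parametrix or a symbolic expansion only to a finite order, depending on $n$. Their constants therefore involve only a fixed number of derivatives of $g$. This determines $k_0$ and makes the estimates uniform on $\mathcal G_B$.

### 2.3. Proof of Proposition 2.1

There may be many quasimodes of nearly equal energy, and we must show that no combination of them fails to radiate. We sort quasimodes by the number $I$ of small balls they occupy. A quasimode occupying $I$ balls is described by far fewer than $I^{1-1/n}$ numbers. On the other hand, its smallness on $U$ imposes about $I^{1-1/n}$ independent conditions on the metric. A union bound then applies. Sorting vectors by sparsity in this way follows the invertibility theory of random matrices [RV].

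#### 2.3.1. Four lemmas

Set $\eta=\lambda^{-2n-5}$ and $\delta=1/(4ns)$. For $E\in[\lambda^2,4\lambda^2]$, let $\mathcal K_E$ be the real spectral subspace of $H$ for $[E-\eta,E+\eta]$. Call a metric *unclustered* if
$$\dim\mathcal K_E\le\lambda^{n-1-\delta}$$
for every such $E$ for which $\mathcal K_E$ contains a unit vector $v$ with $\|v\|_{L^2(U)}\le\lambda^{-1}$.

**Lemma 2.2.** *If $a_j\ge B^{-1}j^{-s}$ for $j\le\lambda$, the probability that $g_\phi$ lies in $\mathcal G_B$ and is not unclustered is at most $\lambda^{-2}$.*

Let $\Lambda=K_1\log\lambda$, with $K_1$ a large constant. A *cell* is a ball of radius $\Lambda/\lambda$ centered at a point of a fixed maximal $\Lambda/\lambda$-separated subset of $Y$. The cells cover $Y$ with bounded overlap, and there are at most $\lambda^n$ of them. Fix a ball $U'$ with center $x_0$ and closure in $U$.

In the next three lemmas, $g\in\mathcal G_B$ and $E\in[\lambda^2,4\lambda^2]$. The first fixes $K_1$.

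**Lemma 2.3.** *Let $(\omega_\alpha)_{\alpha\in T}$ be a finite orthonormal family, and put $\mathcal Ou=\big(u|_{U'},(\langle u,\omega_\alpha\rangle)_{\alpha\in T}\big)$. Suppose that*
$$\|u\|\le\lambda^{O(1)}\big(\|(H-E)u\|+\|\mathcal Ou\|\big),\qquad u\in H^2.\tag{2.7}$$
*Let $S$ be a set of $I$ cells, none contained in $U$. Then there is a complex subspace $Z\subset H^2$ with $\dim Z\ge c\Lambda^{-2n}I^{1-1/n}$ such that every unit vector $z\in Z$ satisfies*
$$(H-E)z=\mathcal O^*\psi\ \text{ with }\ \|\psi\|\le\lambda^{O(1)},\qquad \max_{D\in S}\|z\|_{L^2(D)}\ge\lambda^{-O(1)}.$$

**Lemma 2.4.** *There is an integer $A\geq 1$ with the following property. Let $D$ be a cell, $g'\in\mathcal G_B$, $\mu\in[\lambda,2\lambda]$ and $0<\tau\le1/\lambda$. Suppose $\|u\|,\|z\|\le C$, $\|(H_{g'}-\mu^2)u\|\le\tau^A$, and $(H_g-E)z=0$ on $4D$. If $u$ and $z$ both have $L^2(D)$ norm at least $\tau$, then $\|uz\|_{L^2(D)}\ge\tau^A$.*

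Put $b=(n-2)/2$, and for $y\in\mathbb C^J$ write $V_y=\zeta\sum_{j\le J}y_je_j$.

**Lemma 2.5.** *For every $P\in H^1(M)$, cell $D$ and $J\ge1$, there is $y\in\mathbb C^J$ with $|y|\le1$ such that*
$$|\langle(bH+2E)V_y,P\rangle|\ge\|P\|_{L^2(D)}-C(J^{-1/n}+e^{-c\lambda})\|P\|_{H^1}.$$

These lemmas are proved in §§2.4–2.6.

#### 2.3.2. Sorting the quasimodes

Let $L=\lceil2n^2/\delta\rceil$. Let $\tau_0=\lambda^{-n_0}$, where the integer $n_0=n_0(n)\geq n$ exceeds all the exponents $O(1)$ below. Define
$$J_\ell=\tau_\ell^{-n(A+2)},\qquad \tau_{\ell+1}=J_\ell^{-2(s+1)},\qquad 0\le\ell<L.$$
These are fixed powers of $\lambda$. Choose $N$ so that $\lambda^N=\lambda/\tau_L$.

Suppose $g_\phi\in\mathcal G_B$ and (2.1) fails. Take a real or imaginary part and project spectrally onto $[\mu^2-1,\mu^2+1]$. This produces a real $u$ which satisfies (2.3) and
$$\|u\|=1,\qquad\|(H_{g_\phi}-\mu^2)u\|+\|u\|_{L^2(U)}\le\tau_L.\tag{2.8}$$
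Here and in the next definition we use the volume of $\hat g$. Let $S_\ell(u)$ be the set of cells with $\|u\|_{L^2(D)}\ge\tau_\ell$. For $\ell<L$, none of these is contained in $U$.

By (2.4), $\|u\|_{L^2(Y)}\ge c$. The cells outside $S_0$ carry negligible mass, and by (2.3) each cell carries mass at most $C\Lambda^n/\lambda$. Therefore
$$c\lambda\Lambda^{-n}\le|S_0|\le|S_1|\le\dots\le|S_L|\le\lambda^n.\tag{2.9}$$
So for some $\ell<L$,
$$|S_{\ell+1}|\le\lambda^{n/L}|S_\ell|.\tag{2.10}$$

Let $\mathcal E_\ell$ be the event that $g_\phi\in\mathcal G_B$ is unclustered and has such a $u$ satisfying (2.10). It is a projection of a Borel set, hence universally measurable. By Lemma 2.2, it suffices to prove $\mathbb P(\mathcal E_\ell)\le\lambda^{-2}$. Fix $\ell$ and abbreviate
$$J=J_\ell,\qquad a=J^{-s-1},\qquad \tau=\tau_{\ell+1}=a^2.$$

#### 2.3.3. Reduction to a small potential

Since $a\le a_j$ for $j\le J$, the field $\phi$ has the law of $\phi'+aV_{\xi'}$, where $\xi'$ is a standard Gaussian in $\mathbb R^J$ independent of $\phi'$. We discard the event $|\xi'|>J$, whose probability is at most $1/J$, and condition on $\phi'$.

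If no remaining value of $\xi'$ gives $\mathcal E_\ell$, there is nothing to prove. Otherwise fix one such value and call the resulting metric $g_0$. From now on $H=H_{g_0}$. The metrics to be considered are $e^{2V_y}g_0$ with $|y|\le2aJ$, where $y\in\mathbb R^J$ is Gaussian with covariance $a^2\mathrm{Id}$ and some mean.

For $V=V_y$ and $v=e^{bV}u$, direct computation gives
$$e^{(b+2)V}(H_{e^{2V}g_0}-E)u=(H-E+Q_y)v,\qquad Q_y=-e^{-bV}He^{bV}+E(1-e^{2V}).$$
Since $\|e_j\|_{C^2}\le Cj^{3/2}$, we have $\|V\|_{C^2}\le CaJ^3$. With $q=aJ^4$, it follows that
$$\|Q_y\|_\infty\le q,\qquad \|Q_y+(bH+2E)V_y\|_\infty\le q^2.\tag{2.11}$$

Call $(y,u)$ a *bad pair* if $|y|\le 2aJ$ and $u$ witnesses $\mathcal E_\ell$ for $e^{2V_y}g_0$. Its *type* is $(E,I)$, where $I=|S_\ell(u)|$ and $E$ is a point nearest to $\mu^2$ in a fixed grid of mesh $\tau$ in $[\lambda^2,4\lambda^2]$. For a bad pair of this type,
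$$\|(H-E+Q_y)v\|+\|v\|_{L^2(U)}\le C\tau.\tag{2.12}$$

Fix a type which occurs. By (2.11) and (2.12), $v$ lies within $Cq/\eta\le\lambda^{-2}$ of $\mathcal K_E$. Since $g_0$ is unclustered,
$$k:=\dim\mathcal K_E\le\lambda^{n-1-\delta}.$$

#### 2.3.4. Sampling

Up to a null set, partition $Y\cup U$ into $\lambda^{O(1)}$ pieces $\Omega_\alpha$ of positive volume and diameter at most $\lambda^{-n-2}$, each contained in $Y$ or in $U$. Let $\omega_\alpha$ be their normalized indicators and put $\Sigma v=(\langle v,\omega_\alpha\rangle)_\alpha$. By (2.3) and (2.4), $|\Sigma v|\ge c\|v\|$ on $\mathcal K_E$. Let $\Pi$ be the matrix of the orthogonal projection onto $\Sigma\mathcal K_E$. By (2.3),
$$\Pi_{\alpha\alpha}\le C\lambda^{n-1}\operatorname{vol}\Omega_\alpha.$$

Choose a set $T$ of $k$ indices with probability $\det\Pi_T$, the principal minor. This is volume sampling, as in [AB]. The Cauchy–Binet formula shows that these probabilities sum to $1$ and that $\mathbb P(\alpha\in T)=\Pi_{\alpha\alpha}$. The principal minors of order $k-1$ sum to $k$, so
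$$\mathbb E\operatorname{tr}\Pi_T^{-1}\le\sum_T\sum_{\alpha\in T}\det\Pi_{T\setminus\alpha}\le\lambda^{O(1)}.$$
For each cell $D$,
$$\mathbb E\,\#\{\alpha\in T:\Omega_\alpha\cap4D\ne\emptyset\}\le C\Lambda^n/\lambda.\tag{2.13}$$

We claim that for each bad pair of type $(E,I)$, the following three properties hold together with probability at least $1/2$. When they do, we call $T$ *adapted* to the pair.

1. The family $(\omega_\alpha)_{\alpha\in T}$ satisfies (2.7).
2. For at least half of the cells $D\in S_\ell(u)$, the ball $4D$ meets no $\Omega_\alpha$ with $\alpha\in T$.
3. The number of $\alpha\in T$ with $|\langle v,\omega_\alpha\rangle|>C\tau$ is at most
$$p:=\lambda^{-\delta/(3n)}I^{1-1/n}.$$

Each will hold with probability at least $9/10$, by Markov's inequality.

For the first, every $w\in\Sigma\mathcal K_E$ satisfies $|w|^2\le(\operatorname{tr}\Pi_T^{-1})\sum_{\alpha\in T}|w_\alpha|^2$. Moreover the component of any $u\in H^2$ orthogonal to $\mathcal K_E$ has norm at most $\eta^{-1}\|(H-E)u\|$. Together these give (2.7). The second property follows from (2.13).

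For the third, the coefficient is $O(\tau)$ if $\Omega_\alpha\subset U$, or if $\Omega_\alpha\subset Y$ meets no cell of $S_{\ell+1}(u)$. By (2.10) and (2.13), with probability at least $9/10$ the number of other indices in $T$ is at most
$$\min\big(C\Lambda^n\lambda^{n/L-1}I,\ k\big)\le\big(C\Lambda^n\lambda^{n/L-1}I\big)^{1-1/n}\big(\lambda^{n-1-\delta}\big)^{1/n}\le p.$$
The last step uses $(n-1)/L\le\delta/(2n)$. This proves the claim.

#### 2.3.5. Comparison of two quasimodes

Fix $T$, and consider the bad pairs of type $(E,I)$ to which it is adapted. For each, replace the coefficients $\langle v,\omega_\alpha\rangle$, $\alpha\in T$, of size at most $C\tau$ by zero, and round the others to multiples of $\tau$. Two pairs are in the same *class* if the results agree. By property 3, there are at most $(C\lambda^n/\tau)^p\le\tau^{-2p}$ classes.

Fix a class and a member $(y_*,u_*)$. Let $(y,u)$ be any other member and put $d=v-v_*$. Then $\|\mathcal Od\|\le\lambda^{O(1)}\tau$, and by (2.12),
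$$(H-E)d=-(Q_y-Q_{y_*})v_*-Q_yd+O(\tau).$$
By (2.7), $\|d\|\le\lambda^{O(1)}q$. Inserting this and (2.11) gives
$$(H-E)d=v_*\,(bH+2E)V_{y-y_*}+O(\lambda^{O(1)}q^2).\tag{2.14}$$

Apply Lemma 2.3 to the cells given by property 2 for $u_*$. We obtain a space $Z$ of dimension $m\ge c\Lambda^{-2n}I^{1-1/n}$. For unit $z\in Z$ we have $\langle(H-E)d,z\rangle=\langle\mathcal Od,\psi\rangle$. So (2.14) yields
$$|\langle(bH+2E)V_{y-y_*},v_*z\rangle|\le\lambda^{O(1)}q^2\le a^2J^9.\tag{2.15}$$

We show that these are $m$ independent conditions on $y$. Each unit $z\in Z$ has norm at least $\tau_\ell$ on one of the chosen cells $D$, and so does $u_*$. The ball $4D$ meets neither $U'$ nor a sampled piece, so $(H-E)z=0$ there. Lemma 2.4 gives $\|v_*z\|_{L^2(D)}\ge c\tau_\ell^A$. Also $\|v_*z\|_{H^1}\le\lambda^{O(1)}$, by (2.3) and the equation for $z$. By Lemma 2.5 and the choice of $J$,
$$\sup_{|y'|\le1}|\langle(bH+2E)V_{y'},v_*z\rangle|\ge c\tau_\ell^A.$$

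Let $\mathcal L$ be the linear map taking $y'\in\mathbb C^J$ to this antilinear functional of $z\in Z$. We have shown that $\mathcal L^*\mathcal L$ has $m$ eigenvalues at least $c\tau_\ell^{2A}$. The entrywise real part of $\mathcal L^*\mathcal L$ represents $|\mathcal Ly'|^2$ on $\mathbb R^J$. It dominates $\frac12\mathcal L^*\mathcal L$, so it has the same property. By (2.15), the projection of $y-y_*$ onto a fixed $m$-dimensional subspace of $\mathbb R^J$ has length at most $a^2J^{10}$.

Thus the parameters $y$ of the whole class lie in a set of Gaussian measure at most
$$(aJ^{10})^m\le a^{m/2}=\tau^{m/4}.$$

#### 2.3.6. Conclusion

By (2.9), both $p$ and $m/p$ tend to infinity with $\lambda$, uniformly. Summing over the classes, the parameters of the bad pairs to which $T$ is adapted lie in a set of measure at most $\tau^3$.

For each bad pair, $T$ is adapted with probability at least $1/2$. Averaging over $T$, the parameters of all bad pairs of type $(E,I)$ lie in a set of measure at most $2\tau^3$. There are at most $4\lambda^{n+2}/\tau$ types. Hence
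$$\mathbb P(\mathcal E_\ell)\le J^{-1}+8\lambda^{n+2}\tau^2\le\lambda^{-2}.\qquad∎$$

### 2.4. Proof of Lemma 2.2

We first show that, with high probability, all unit vectors in a cluster have nearly the same mass distribution. This is a quantitative form of the splitting of multiple eigenvalues [Uh]. We then bound the dimension by a trace argument like that of [Li].

Let $r=\lambda^{-2\delta}$ and let $\{x_i\}$ be a maximal $r$-separated subset of $M$. Take bumps $0\le\beta_i\le1$, equal to $1$ on $B(x_i,r)$ and supported in $B(x_i,2r)$, whose derivatives of order $l$ are $O(r^{-l})$. We claim that outside an event of probability $\lambda^{-2}$, if $g_\phi\in\mathcal G_B$, then
$$\Big|\int\zeta\beta_i\,(v_1^2-v_2^2)\Big|\le\lambda^{-1/2}\quad\text{for all } i,\ E \text{ and unit } v_1,v_2\in\mathcal K_E.\tag{2.16}$$

Fix $\beta=\beta_i$ and let $\beta'=\sum_{j\le\lambda}c_je_j$ be its truncated expansion. Then
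$$\|\beta-\beta'\|_{C^2}\le\lambda^{-1},\qquad\sum_{j\le\lambda}c_j^2/a_j^2\le C\|\beta\|_{H^{ns}}^2\le\lambda^2.$$
With $h=\zeta\beta'$ we can therefore write $\phi=\phi^\perp+th$, where $t$ is a centered Gaussian, independent of $\phi^\perp$, with density at most $\lambda$. Condition on $\phi^\perp$. Consider a unit interval of values of $t$ on which the metric belongs to $\mathcal G_B$ at least once. On its triple, the metrics are uniformly comparable to $\hat g$.

After a unitary conjugation, the Dirichlet form at $t_0+t$, written in the metric at $t_0$, is
$$\mathfrak q_t(v)=\int e^{-2th}\big|\nabla v-\tfrac{nt}2v\nabla h\big|^2 .$$
For $l\le C\lambda^n$, let $\Phi_l(t)$ be the sum of the first $l$ eigenvalues, each of which is $O(\lambda^2)$. By Ky Fan's principle, $\Phi_l(t_0+t)$ is the minimum of $\sum_{j\le l}\mathfrak q_t(v_j)$ over orthonormal families. Testing with the eigenfunctions at $t_0$ bounds it above by a quadratic in $t$ which agrees with it at $t=0$, with linear and quadratic coefficients $O(\lambda^{n+2})$. Place the origin in our interval. Then $\Psi_l(t)=\Phi_l(t)-C\lambda^{n+2}t^2$ is concave on the tripled interval, with $|\Psi_l'|\le C\lambda^{n+2}$.

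Suppose the metric at $t_0$ lies in $\mathcal G_B$ and violates (2.16) for this $\beta$. For unit $v\in\mathcal K_E$,
$$\mathfrak q_0'(v)=-2\int h\,vHv+b\int v^2\Delta h=-2E\int\zeta\beta v^2+O(\lambda).$$
So two unit vectors of $\mathcal K_E$ have values of $\mathfrak q_0'$ differing by at least $\lambda^{3/2}$. Let $l-1$ be the number of eigenvalues below $E-\eta$. Test $\Phi_l(t_0+\eta)$ with the first $l-1$ eigenfunctions and the vector with the smaller value. Test $\Phi_l(t_0-\eta)$ with the same eigenfunctions and the other vector. This gives
$$\Psi_l(t_0+\eta)+\Psi_l(t_0-\eta)-2\Psi_l(t_0)\le4\eta-\eta\lambda^{3/2}\le-\eta\lambda.$$

Thus $\Psi_l'$ drops by at least $\lambda$ across $[t_0-\eta,t_0+\eta]$. There are at most $C\lambda^{n+1}$ disjoint intervals of this kind. Summing over $l$, the exceptional $t_0$ have measure at most $C\eta\lambda^{2n+1}$ in each unit interval. The suprema of the Gaussian density over consecutive unit intervals sum to $O(\lambda)$, and there are $O(r^{-n})$ bumps. The total probability is at most $C\lambda^{-3}r^{-n}\le\lambda^{-2}$, as claimed.

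Now assume (2.16), and let $\mathcal K_E$ contain a unit vector of norm at most $\lambda^{-1}$ on $U$. Let $m_i$ be the maximum of $\int_{B(x_i,r)}v^2$ over unit $v\in\mathcal K_E$. Choose $i$ to maximize $\zeta(x_i)^{2n}m_i$. By (2.4) this maximum is at least $cr^n$, so $\zeta(x_i)\ge cr^{1/2}$. Hence $\zeta$ is comparable to $\zeta(x_i)$ on $B(x_i,4r)$. By maximality, and by (2.16) together with $r^n\gg\lambda^{-1/2}$, every unit $v\in\mathcal K_E$ satisfies
$$\int_{B(x_i,3r)}v^2\le Cm_i,\qquad\int_{B(x_i,2r)}v^2\ge cm_i.\tag{2.17}$$

Take an even Schwartz function $\vartheta\ge0$, with $\vartheta\ge1$ near $0$ and $\hat\vartheta$ supported close to $0$. Put
$$\Theta=\vartheta\big(r(\sqrt H-\sqrt E)\big)+\vartheta\big(r(\sqrt H+\sqrt E)\big).$$
By finite propagation speed, its kernel is supported within distance $r$ of the diagonal. By (a), $\int|\Theta(x,x')|^2dx'\le C\lambda^{n-1}/r$. Every unit $v\in\mathcal K_E$ equals $\Theta v'$ for some $v'\in\mathcal K_E$ with $\|v'\|\le1$. So the first inequality in (2.17) gives
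$$|v(x)|^2\le C\lambda^{n-1}r^{-1}m_i\quad\text{on }B(x_i,2r).$$
The supremum of the left side over $v$ is the sum of the squares of an orthonormal basis. Integrating it and using the second inequality in (2.17), we obtain
$$\dim\mathcal K_E\le C(\lambda r)^{n-1}\le\lambda^{n-1-\delta}.\qquad∎$$

### 2.5. Proof of Lemma 2.3

From each cell we send a wave packet to $U'$ along a minimizing geodesic, and we compute its flux. Related wave packet arguments give lower bounds for resolvents in [BBR].

#### 2.5.1. The wave packets

Put $\mu=\sqrt E$. Fix $\kappa>0$ so small that $B_g(x_0,10\kappa)\subset U'$ and that (c) holds for $\rho$ supported in $(-5\kappa,5\kappa)$. Keeping a fixed proportion of the cells, we may assume their centers $x_i$ satisfy
$$|d_g(x_i,x_0)-t_1|\le\kappa$$
for a single $t_1\ge10\kappa$. We still denote their number by $I$.

Let $\gamma_i$ be a minimizing geodesic from $x_i$ to $x_0$. Take a smooth chart centered at $x_i$, normalized by a linear map so that $g(x_i)$ is the identity. Let $\theta_i$ be the initial direction of $\gamma_i$, and put
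$$f_i(x)=\mu^nG_i(\mu x)1_{D_i}(x),\qquad G_i(x)=e^{ix\cdot\theta_i-|x|^2/\Lambda}.$$
Then
$$\|f_i\|_{L^1}\le C\Lambda^{n/2},\qquad\|f_i\|\le C\lambda^n,\qquad\hat G_i(\omega)=(\pi\Lambda)^{n/2}e^{-\Lambda|\omega-\theta_i|^2/4}.$$
The truncation to $D_i$, and the frequencies outside a fixed neighborhood of $\mu\theta_i$, each contribute $O(\lambda^{n}e^{-c\Lambda})$ in $L^2$. We choose $K_1$ so large that $f_i=\sigma_i(x,D/\mu)f_i+O(\lambda^{-K})$, with $\sigma_i$ as in (d).

#### 2.5.2. The Gram matrix

Let $\rho$ be real and even, equal to $1$ on $[-4\kappa,4\kappa]$ and supported in $(-5\kappa,5\kappa)$. Set
$$\mathcal S=2\mu(\sqrt H+\mu)^{-1}\hat\rho(\sqrt H-\mu).$$
Expand the first factor to order $n$ in powers of $(\sqrt H-\mu)/2\mu$. Each term is covered by (c), and by (a) the remainder has kernel $O(\mu^{-1})$. So the kernel of $\mathcal S$ also satisfies (2.5) and (2.6).

Let $\Gamma$ be the Hermitian matrix of the form $\mu^{1-n}\langle\mathcal Sf_c,f_c\rangle$, where $f_c=\sum c_if_i$. By (2.6),
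$$\Gamma_{ii}=(2\pi)^{1-n}\int_{S^{n-1}}|\hat G_i|^2+o(1)\ge c_0>0.$$
The $j$-th nearest cell $D$ to $D_i$ satisfies $1+\mu\operatorname{dist}(D_i,D)\ge cj^{1/n}$. So (2.5) gives
$$\sum_{i,j}|\Gamma_{ij}|^2\le C\Lambda^{2n}I\sum_{j\le I}j^{-(n-1)/n}\le C\Lambda^{2n}I^{1+1/n}.$$
The eigenvalues of $\Gamma$ exceeding $c_0/2$ have sum at least $c_0I/2$. By Cauchy–Schwarz, their eigenvectors span a space $\mathcal C$ of dimension at least $c\Lambda^{-2n}I^{1-1/n}$.

#### 2.5.3. The flux

Let $f=f_c$ with $c\in\mathcal C$ and $|c|=1$. Take a smooth real $\chi(t)$ equal to $1$ for $t\le t_1$ and $0$ for $t\ge t_1+\kappa$, and define
$$w=i(\sqrt H+\mu)^{-1}\int_0^\infty\chi(t)e^{-it(\sqrt H-\mu)}f\,dt.$$
Integration by parts gives
$$(H-E)w=f+\int\chi'(t)e^{-it(\sqrt H-\mu)}f\,dt.$$
On the support of $\chi'$ we have $d_g(\gamma_i(t),x_0)\le2\kappa$. So (d) gives
$$(H-E)w=f+f'+O(\lambda^{O(1)-K}),\qquad f'=0\text{ outside } U',\qquad\|f'\|+\|w\|\le\lambda^{O(1)}.\tag{2.18}$$

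For $4\kappa\le t\le t_1+\kappa$ we have $d_g(\gamma_i(t),x_0)\le t_1-3\kappa$, so $B_g(\gamma_i(t),\kappa)$ meets none of our cells. We may therefore replace $\chi$ by $\rho$ in $\langle w,f\rangle$, up to a negligible error. Hence
$$\operatorname{Im}\langle w,f\rangle=\frac1{4\mu}\langle\mathcal Sf,f\rangle+O(\lambda^{O(1)-K})\ge c_0/10.\tag{2.19}$$

#### 2.5.4. Duality

Let $\mathcal A=H-E-i\mathcal O^*\mathcal O$. Since $\|\mathcal Ou\|^2\le\|\mathcal Au\|\|u\|$, (2.7) gives $\|u\|\le\lambda^{O(1)}\|\mathcal Au\|$. The operator is Fredholm of index zero, so it is invertible with $\|\mathcal A^{-1}\|\le\lambda^{O(1)}$.

Put $d=\mathcal A^{-1}f$. Pairing (2.18) with $d$ gives
$$\langle w,f\rangle+\langle w,i\mathcal O^*\mathcal Od\rangle=\langle f,d\rangle+\langle f',d\rangle+O(\lambda^{O(1)-K}).$$
The exponents $O(1)$ do not depend on $K$, so we fix $K=K(n)$ to make all the errors $o(1)$. We have $\operatorname{Im}\langle f,d\rangle=-\|\mathcal Od\|^2\le0$. Taking imaginary parts and using (2.19), we get $\|\mathcal Od\|\ge\lambda^{-O(1)}$.

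Define
$$\psi_c=\mathcal O\mathcal A^{-1}f_c,\qquad z_c=(\mathcal A^*)^{-1}\mathcal O^*\psi_c.$$
Both are linear in $c$, with norms at most $\lambda^{O(1)}|c|$. For $c\in\mathcal C$,
$$\langle f_c,z_c\rangle=\|\psi_c\|^2\ge\lambda^{-O(1)}|c|^2,\qquad(H-E)z_c=\mathcal O^*(\psi_c-i\mathcal Oz_c).$$
Since $f_c$ is supported in the cells, $z_c$ has norm at least $\lambda^{-O(1)}|c|$ on one of them. Thus $Z=\{z_c:c\in\mathcal C\}$ has the required properties. ∎

### 2.6. Proofs of Lemmas 2.4 and 2.5

We use a theorem of Logunov and Malinnikova [LM, Theorem 2.1]. Let $\operatorname{div}(\mathsf A\nabla w)=0$ in a bounded domain $\Omega$, with $\mathsf A$ symmetric, Lipschitz and uniformly elliptic. Let $\Omega_1,\Omega_2\Subset\Omega$, with $|\Omega_1|\ge c>0$. Then
$$\sup_{\Omega_2}|w|\le C\big(\sup_{\Omega_1}|w|\big)^\alpha\big(\sup_\Omega|w|\big)^{1-\alpha}.\tag{2.20}$$
Here $C$ and $\alpha\in(0,1)$ depend only on $\Omega$, $c$, the distances to $\partial\Omega$, and the ellipticity and Lipschitz constants.

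*Proof of Lemma 2.4.* Let $0<\epsilon\le1$. Suppose that $\|(H_{g'}-\mu^2)u\|_{L^2(4D)}\le\epsilon$ and that $|u|\le\epsilon$ on a third of $D$. In $\hat g$-normal coordinates at the center of $D$, put
$$\tilde u(x,t)=u(\Lambda x/\lambda)\,e^{\mu\Lambda t/\lambda},\qquad|x|<4,\ |t|<4.$$
Since $e^{\Lambda}$ is a power of $\lambda$, we have $\|\tilde u\|_{L^2}\le\lambda^C$ and $\|\operatorname{div}(\mathsf A\nabla\tilde u)\|_{L^2}\le\lambda^C\epsilon$, for a matrix $\mathsf A$ with uniform ellipticity and Lipschitz bounds.

Subtract the solution with the same right side and zero boundary values, whose $L^2$ norm is at most $\lambda^C\epsilon$. The difference $w$ solves the homogeneous equation and is bounded by $\lambda^C$ on $\{|x|,|t|<3\}$. By Chebyshev's inequality, $|w|\le\lambda^C\epsilon$ on a subset of $\{|x|,|t|<1\}$ of measure at least $c$. Applying (2.20) to the real and imaginary parts gives
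$$\|u\|_{L^2(D)}\le\lambda^C\epsilon^\alpha.$$

For $\epsilon=\tau^{A_1}$ with $A_1$ large, this contradicts $\|u\|_{L^2(D)}\ge\tau$. So $|u|>\tau^{A_1}$ on two thirds of $D$, provided $A\ge A_1$. The same holds for $z$. Then $|uz|>\tau^{2A_1}$ on a third of $D$, and any integer $A\ge2A_1+n$ works. ∎

*Proof of Lemma 2.5.* We may assume $P\ne0$ on $D$. Let
$$f=1_DP/\|P\|_{L^2(D)},\qquad w=(bH+2E)^{-1}f.$$
Take a smooth $\chi$ equal to $1$ on $\{\zeta\ge1/(4B)\}$ and supported in $\{\zeta>1/(5B)\}$. The support of $1-\chi$ lies at a fixed distance from $D$. If $b>0$, the energy estimate with weight $e^{c\lambda\operatorname{dist}(\cdot,D)}$ shows that $w$ is $O(e^{-c\lambda})$ in $H^1$ there. If $b=0$, then $w$ vanishes there. In both cases
$$(bH+2E)(\chi w)=f+O_{L^2}(e^{-c\lambda}).$$

The function $W=\chi w/\zeta$ satisfies $\lambda^2\|W\|+b\|W\|_{H^2}\le C$. Let $y$ consist of its first $J$ coefficients in the basis $e_j$, so that $|y|\le1$. By Weyl's law for $\hat g$, the remaining part $W^\perp$ satisfies
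$$\lambda^2\|W^\perp\|_{H^{-1}}+b\|W^\perp\|_{H^1}\le CJ^{-1/n}.$$
Since $V_y=\chi w-\zeta W^\perp$, we get
$$(bH+2E)V_y=f+O_{H^{-1}}(J^{-1/n}+e^{-c\lambda}).$$
Pairing with $P$ proves the lemma. ∎

## 3. Quasimodes

It remains to prove the sharpness statement in Theorem 1. We use Ralston's construction [Ra2]. Suppose a closed geodesic of a smooth metric has Floquet multipliers $e^{\pm i\theta_1},\dots,e^{\pm i\theta_{n-1}}$, with $\theta_1,\dots,\theta_{n-1},\pi$ real and rationally independent. Then there are $\lambda_l\to\infty$ and unit vectors $u_l$, supported in any given neighborhood of the geodesic, with $\|(\Delta+\lambda_l^2)u_l\|=O(\lambda_l^{-\infty})$.

**Theorem 3.** *Let $\zeta>0$ on $X_0$. There are a smooth metric $g$ and a cutoff $\chi$ such that, for every positive rapidly decreasing sequence $a_j$, the following holds with positive probability: along some sequence $\lambda_l\to\infty$,*
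$$\|\chi R_\phi(\lambda_l+i0)\chi\|\ge c_N\lambda_l^N\qquad\text{for every }N.$$

*Proof.* Take an embedded circle with trivial normal bundle in the interior of $X_0$. Choose $g$ so that near it
$$g=\Big(1-\sum\omega_i^2y_i^2\Big)dt^2+dy^2,\qquad t\in\mathbb R/\mathbb Z,\qquad0<\omega_1<\dots<\omega_{n-1}<\pi.$$
The circle $y=0$ is a closed geodesic with simple multipliers $e^{\pm i\omega_i}$. For $\phi$ near $0$ in $C^4$ it persists, and its angles $\theta(\phi)$ depend on $\phi$ in a $C^1$ way.

If $\phi=-\frac12\sum\epsilon_iy_i^2$ near the circle, the angles are $(\omega_i^2+\epsilon_i)^{1/2}$. So $d\theta(0)$ is surjective. By density, it remains surjective on the span of finitely many of the functions $\zeta e_j$. By continuity, $d\theta$ is surjective on that span throughout a $C^4$ neighborhood of $0$. This neighborhood has positive probability.

Condition on the remaining coefficients. Within the neighborhood, each rational relation among $\theta_1,\dots,\theta_{n-1},\pi$ defines a hypersurface, so it has probability zero. Ralston's quasimodes therefore exist with positive probability. Take $\chi=1$ on their supports. Since compactly supported functions are outgoing,
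$$u_l=\chi R_\phi(\lambda_l+i0)\chi\,(-\Delta_{g_\phi}-\lambda_l^2)u_l,$$
and the lower bound follows. ∎

Together, Theorems 1 and 3 give smooth metrics whose cutoff resolvent exceeds every power of $\lambda$ along a sequence, yet is $O(F)$ for any superpolynomial $F$ chosen in advance.
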